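\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{th}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corn}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{warn}[thm]{Warning}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ch}{ch}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
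\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}

\title{Two Vanishing Theorems for the Cohomology of the Steenrod Algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Gugenheim and May, matric Massey products of one-dimensional classes generate the cohomology of the Steenrod algebra and of its associated graded algebra. We prove two theorems, valid at every prime and in all degrees, that say where these products can be nonzero. The first is a vanishing line of a new kind: if no power of $Sq^0$ kills a class in bidegree $(s,t)$ of the mod $2$ Adams $E_2$ page, then $s$ is at most twice the \emph{odd part} of $t$, and similarly at odd primes. The second says that each weight space of the $E_2$ page of the May spectral sequence lies in cohomological degrees of a single parity. This determines that page additively at every prime. The same argument computes the character of $H^s(U_1,\Bbbk)$, where $U_1$ is the Frobenius kernel of a maximal unipotent subgroup of any reductive group in any positive characteristic.
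\end{abstract}

\tableofcontents

\section{Introduction}

The $E_2$ page of the Adams spectral sequence is the cohomology of the Steenrod algebra $\cA$. Any bounded part of it can be found by machine, but statements that hold in all degrees are scarce. Whole lines are known only for $s\le 5$ when $p=2$ \cite{chen}, and for $s\le 3$ when $p$ is odd \cite{aikawa}.

One statement that does hold in all degrees is due to Gugenheim and May \cite{gm}: every class can be built from the line $s=1$ by matric Massey products. Aitken \cite{aitken} gives an analogue for the classes surviving to a fixed page, with a view to finding differentials by Leibniz rules. A generation theorem provides each class with a name. It does not say which names denote nonzero classes, or how many classes there are. This paper proves two theorems that address these questions.

The first concerns names that can be repeated. At the prime $2$, the ring endomorphism $Sq^0$ takes $h_i$ to $h_{i+1}$, and so raises all the indices in a Massey product. Applied to $c_0\in\langle h_1,h_0,h_2^2\rangle$, it produces an infinite sequence of nonzero classes $c_j$. Applied to $h_0^4$, it produces $h_1^4=0$. We say that a class \emph{generates a family} if no power of $Sq^0$ kills it. The classes $h_j$, $h_j^2$ and $h_j^3$ form families, and Minami's New Doomsday Conjecture \cite{minami} predicts that only finitely many members of any family survive. We refer to Burklund and Xu \cite{bx} for a recent account.

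To include odd primes, let $\cP$ be the algebra of reduced powers and let $q=2p-2$. For $p=2$, let $\cP=\cA$ and $q=1$. The $p$-th power map of the dual of $\cP$ induces a ring map
\[
P^0:\Ext_{\cP}^{s,t}(\FF_p,\FF_p)\to\Ext_{\cP}^{s,pt}(\FF_p,\FF_p),
\]
which is $Sq^0$ when $p=2$. At odd primes the corresponding operation on the Adams $E_2$ page factors through this one.

\begin{thmA}
Let $x\in\Ext_{\cP}^{s,t}(\FF_p,\FF_p)$, where $t=qp^nN$ with $n\ge0$ and $N\ge 1$. If $s>pN$, then some power of $P^0$ kills $x$.
\end{thmA}

Connectivity shows that the group itself vanishes for $s>p^nN$. The content of the theorem is that $n$ drops out. At the prime $2$, a class generating a family has $s$ at most twice the odd part of $t$, and the Kervaire classes attain this bound.

\begin{corn}\leavevmode
\begin{enumerate}
\item At the prime $2$, the only classes that generate a family and whose internal degree is a power of $2$ are the Hopf classes $h_j$ and the Kervaire classes $h_j^2$.
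\item If $x$ has bidegree $(s,qp^nN)$ and $p^es>pN$, then $\big((P^0)^jx\big)^{p^e}=0$ for all large $j$.
\item For all large $j$, we have $g_j^2=0$ at the prime $2$ and $b_j^p=0$ at odd primes.
\end{enumerate}
\end{corn}

The closest earlier statement is Palmieri's conjecture that every class with $s>0$ becomes nilpotent after inverting $P^0$ \cite[Conjecture 4.1]{hanoi}. He proved it for $p=2$, without an exponent \cite[Theorem 4.2]{hanoi}; see \cite{palmieri} for recent work at odd primes. Part (2) gives an explicit exponent at every prime. Part (3) shows that Toda's differential $d_{2p-1}(b_1)=h_0b_0^p$ cannot extend to nonzero Adams differentials $d_{2p-1}(b_{j+1})=h_0b_j^p$ for all $j$, although a pattern of this form does occur in the Adams--Novikov spectral sequence \cite{ravenel}.

The proof uses the Singer construction \cite{singer}, whose connection with $Sq^0$ appears in Mahowald and Ravenel's work on root invariants \cite{mr}. The new step is to show that, once $P^0$ is inverted, the inclusion of the bottom cell into this construction is split injective on cohomology. We write the retraction down using Ore's adjoint of an additive polynomial \cite{ore}. After $n$ iterations, the inclusion factors through a Steinberg summand, to which a freeness theorem of Mitchell \cite{mitchell} applies.

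Our second theorem counts classes. The May spectral sequence \cite{maythesis,may66} computes the cohomology of $\cA$ from that of the associated graded algebra $E^0\cA$, to which the Gugenheim--May theorem also applies. Its $E_2$ page has been a basic tool since 1964. At the prime $2$, Lin \cite{lin} conjectures a presentation of this page and verifies it for a large subalgebra. At odd primes we know of no description of the whole page, even a conjectural one.

The page has a fine grading. Let $e_0,e_1,\dots$ be a basis of a free abelian group. Give $\xi_i^{p^j}$ the \emph{weight} $e_{i+j}-e_j$, and for odd $p$ give $\tau_i$ the weight $e_i$. Write $E^s_\mu$ for the part of $\Ext^s_{E^0\cA}(\FF_p,\FF_p)$ of weight $\mu=(\mu_0,\dots,\mu_n)$. The weight determines both the internal degree and the May filtration. For $k\ge0$, let $\Sigma_k$ be the set of rearrangements $\sigma=(\sigma_0,\dots,\sigma_n)$ of $(-k,1,2,\dots,n)$ in which entries that are congruent modulo $p$ appear in increasing order.

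\begin{th}
Let $k=\sum\mu_i$. Then $E^s_\mu=0$ unless $k\geq 0$ and there is a $\sigma\in\Sigma_k$, necessarily unique, such that $\mu_i\equiv i-\sigma_i\pmod p$ for all $i$ and $(-1)^{s-k}=\sgn(\sigma)$. For odd $p$,
\[
\sum_{s,\mu}\dim E^s_\mu\; x^\mu=\sum_{k=0}^{p-1}\;\sum_{\sigma\in\Sigma_k}\;\prod_{i=0}^n x_i^{\,i-\sigma_i}\prod_{\sigma_i\equiv-k}\frac1{1-x_i^p}\prod_{\substack{i<j\\ \sigma_i\not\equiv\sigma_j}}\frac1{1-x_j^p/x_i^p}.
\]
For $p=2$, the same formula holds with only the term $k=0$ and without the middle product. Each individual dimension $\dim E^s_\mu$ is given by the recursion in Theorem \ref{mayrec}.
\end{th}

The even part of $E^0\cA$ is the restricted enveloping algebra of the strictly triangular matrices, and most of the proof works for any root system.

\begin{thmC}
Let $U$ be a maximal unipotent subgroup of a connected reductive group over an algebraically closed field $\Bbbk$ of characteristic $p>0$, and let $U_1$ be its Frobenius kernel. Each weight space of $H^*(U_1,\Bbbk)$ is concentrated in degrees of one parity. Its total dimension is the absolute value of the corresponding coefficient of
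\[
\prod_{\beta>0}\frac{1-e^\beta}{1-e^{p\beta}},
\]
and its dimension in each degree is given by the recursion in Proposition \ref{recursion}.
\end{thmC}

This also gives the character of $H^s(B_1,\lambda)$ for a Borel subgroup $B$ and every weight $\lambda$. For $p$ larger than the Coxeter number, the answer goes back to Friedlander and Parshall \cite{fp} and to Andersen and Jantzen \cite{aj}. For small primes, earlier general computations reach $s=3$ \cite{bnp}, and Bendel's survey \cite{bendel} lists the problem as open. The Steenrod algebra lies in this second regime, since $p$ is fixed and the rank is unbounded. We reduce to rank one in the manner of Demazure's proof of Bott's theorem \cite{demazure} and Andersen's proof of strong linkage \cite{andersen}. The resulting recursion resembles the straightening rules for $q$-wedges \cite{lt}.

Theorems B and C are additive: we do not determine the ring structures. Nor do we prove any nonzero Adams differential.

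\subsection{Roadmap}
In Section \ref{singersec}, we review the description of $\cP$ by additive power series and define the Singer construction in this language.

In Section \ref{familysec}, we prove Theorem A. The retraction is built in Section \ref{retractsec}, and the Steinberg summand enters in Section \ref{steinbergsec}.

In Section \ref{paritysec}, we prove Theorem C. In Section \ref{maysec}, we add the exterior part of the Steenrod algebra and prove Theorem B. These two sections are independent of the previous two.

Section \ref{lemmasec} holds three routine lemmas.

\subsection{Notation and Conventions}
All representations of group schemes are rational. An $\FF_p$-algebra is \emph{perfect} if it is commutative and its $p$-th power map is bijective. We write $\cP(m)$ for the sub-Hopf algebra of $\cP$ generated by the $P^i$ with $i<p^{m+1}$, where $P^i=Sq^i$ if $p=2$. Thus $\cP(-1)=\FF_p$. General facts about algebraic groups and Frobenius kernels can be found in \cite{jantzen}.

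\section{Additive power series and the Singer construction}\label{singersec}

\subsection{Review of the group of additive power series}
For a commutative $\FF_p$-algebra $R$, consider the ring of series
\[
g=a_0+a_1F+a_2F^2+\cdots,\qquad a_i\in R,\quad Fa=a^pF.
\]
We think of $g$ as the additive power series $g(x)=\sum a_ix^{p^i}$, so that multiplication is composition. Let $\GG(R)$ be the group of units of this ring, and let $\Gamma\subset\GG$ be the subgroup scheme on which $a_0=1$. Thus $\GG=\Gamma\rtimes\GG_m$. We write $g^{(1)}=\sum a_i^pF^i$.

Representations of $\GG$ will be \emph{right} representations over $\FF_p$. They are graded by the weights of $\GG_m$, and $\Gamma$ changes a homogeneous vector only by terms of higher weight. Let $\omega^t$ be the character $g\mapsto a_0^t$. Let $M^{(1)}$ denote $M$ with $g$ acting through $g^{(1)}$, so that $(\omega^t)^{(1)}=\omega^{pt}$.

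The cohomology $H^*(\GG,M)$ is computed by the complex of natural maps $c:\GG(R)^s\to M\otimes R$, with differential
\begin{equation}\label{delta}
(\delta c)(g_1,\dots,g_{s+1})=c(g_2,\dots,g_{s+1})+\sum_{i=1}^s(-1)^ic(\dots,g_ig_{i+1},\dots)+(-1)^{s+1}c(g_1,\dots,g_s)\cdot g_{s+1}.
\end{equation}
By Milnor \cite{milnor}, the coordinate ring of $\Gamma$ is dual to $\cP$, with $a_i=\xi_i$. The action $x_i\mapsto g(x_i)$ on a power series ring corresponds to the usual action of the reduced powers. Since $\GG_m$ is linearly reductive, restriction to $\Gamma$ gives an isomorphism
\[
H^s(\GG,\omega^{(p-1)m})\cong\Ext_{\cP}^{s,qm}(\FF_p,\FF_p),
\]
under which $P^0$ raises a cochain to its $p$-th power.

\subsection{The Singer construction}
\begin{lem}\label{division}
For $g\in\GG(R)$, there are unique elements $g*y\in R[[y]]$ and $\kappa(g,y)\in\GG(R[[y]])$ such that
\[
(F-g*y)\,g=\kappa(g,y)\,(F-y).
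\]
The series $g*y$ is a unit multiple of $y$, and
\[
\kappa(g,0)=g^{(1)},\qquad (gh)*y=g*(h*y),\qquad\kappa(gh,y)=\kappa(g,h*y)\,\kappa(h,y).
\]
\end{lem}
\begin{proof}
Every series in $F$ over $R[[y]]$ is uniquely a left multiple of $F-y$ plus a remainder in $R[[y]]$. Indeed, $F^i$ has remainder $y^{(p^i-1)/(p-1)}$, and the resulting sums converge $y$-adically. For uniqueness, if $(\sum c_iF^i)(F-y)$ is constant, then $c_{i-1}=y^{p^i}c_i$ for all $i\ge1$, so every $c_i$ is zero.

The remainder of $g$ is the unit $v=\sum a_iy^{(p^i-1)/(p-1)}$. The remainder of $(F-y')g$ is then $v(v^{p-1}y-y')$. So we must take $g*y=v^{p-1}y$, and this determines $\kappa(g,y)$. Setting $y=0$ gives $\kappa(g,0)=g^{(1)}$, so $\kappa(g,y)$ is invertible. The last two identities follow from uniqueness.
\end{proof}

If $y=x^{p-1}$, then $g*y=g(x)^{p-1}$. Informally, $\kappa(g,y)$ is the map induced by $g$ on the quotient of the additive group by the subgroup that $x$ generates.

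\begin{defn}
The \emph{Singer construction} on a representation $M$ is $\cS M=M[y^{\pm1}]/yM[y]$, with the action
\[
(m\cdot g)(y)=m(g*y)\cdot\kappa(g,y).
\]
\end{defn}
By Lemma \ref{division}, this is a representation, and the constants give a map of representations $\iota:M^{(1)}\to\cS M$. For $p=2$, the representation $\cS\omega^t$ is a regrading of the homology of $\mathbb{R}P^\infty_{-t-1}$, and $\iota$ is the inclusion of the bottom cell.

\section{A vanishing line for families}\label{familysec}

Our strategy is to study the composite
\begin{equation}\label{iterate}
\iota_n:\omega^{p^nt}\to(\cS\omega^t)^{(n-1)}\to(\cS^2\omega^t)^{(n-2)}\to\cdots\to\cS^n\omega^t
\end{equation}
of Frobenius twists of the maps $\iota$. We first show that, on cohomology, it only kills classes that are killed by a power of $P^0$. We then show that it kills everything above the line in Theorem A.

\subsection{Perfect cochains}
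Let $\MM(R)\subset\GG(R)$ be the submonoid of \emph{polynomials} in $F$.

\begin{defn}
A \emph{perfect $s$-cochain} with values in $M$ is a map $\MM(R)^s\to M\otimes R$, defined for perfect $\FF_p$-algebras $R$ and natural in them. These form a complex $\cC^*(M)$ with differential \eqref{delta}. We write $\cH^*(M)$ for its cohomology.
\end{defn}

The map $g\mapsto g^{(1)}$ is an automorphism of $\MM(R)$ when $R$ is perfect. It therefore induces a natural isomorphism $\cC^*(M)\cong\cC^*(M^{(1)})$.

\begin{lem}\label{detect}
Let $s>0$. Every element of the kernel of the restriction map $H^s(\GG,\omega^t)\to\cH^s(\omega^t)$ is killed by a power of $P^0$.
\end{lem}
\begin{proof}
Let $X_l\subset\Gamma^l$ be the reduced closed subscheme of $l$-tuples of polynomials whose degrees add up to at most $s$. It is a finite union of coordinate subspaces, and the face maps preserve these subschemes.

Suppose that a cocycle $c$ restricts to $\delta b$ for a perfect cochain $b$. Evaluating $b$ on the universal tuple gives an element of the perfection of $\FF_p[X_{s-1}]$. For some $j$, its $p^j$-th power lies in $\FF_p[X_{s-1}]$. Since $X_s$ is reduced, $c^{p^j}$ is then a coboundary in $\FF_p[X_\bullet]$. By Lemma \ref{priddy}, it is a coboundary in $\FF_p[\Gamma^\bullet]$.
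\end{proof}

\subsection{The inclusion of the constants has a retraction}\label{retractsec}

\begin{prop}\label{retraction}
For every representation $M$, the map $\iota:\cC^*(M^{(1)})\to\cC^*(\cS M)$ is a split injection of complexes.
\end{prop}

The idea is to solve the equation of Lemma \ref{division} for $g$ instead of $\kappa$.

\begin{proof}
Fix a perfect $\FF_p$-algebra $R$, and form the perfect rings
\[
\cO=\bigcup_jR[[u^{-1/p^j}]],\qquad\cK=\cO[u].
\]
We have $\cK=\mathfrak n\oplus R\oplus\mathfrak m$, where $\mathfrak n$ consists of the finite sums of positive powers of $u$ and $\mathfrak m$ of the series in negative powers. Let $\CT:\cK\to R$ be the projection. Its restriction to $\cO$ is a ring map, and it detects units of $\cO$.

The \emph{adjoint} of a polynomial $h=\sum a_iF^i$ over $\cK$ is the additive map
\[
h^*:\cK\to\cK,\qquad h^*(w)=\sum(a_iw)^{1/p^i}.
\]
One checks on monomials that $(gh)^*=h^*\circ g^*$. Call $w$ a \emph{coordinate} if $w\in u\cO^\times$, and in that case put $y(w)=w^{1/p}/w\in\mathfrak m$. Then
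\begin{equation}\label{kernel}
(F-y(w))^*(w)=0.
\end{equation}
If $\gamma\in\MM(R)$ and $w$ is a coordinate, then so is $\gamma^*w$.

\emph{Step 1: the constant term is invariant.} For $\gamma\in\MM(R)$, let $\tau_\gamma$ be the $R$-algebra endomorphism of $\cK$ that substitutes $\gamma^*u$ for $u$. It preserves $\cO$ and $\mathfrak m$, since $\gamma^*u$ is a coordinate. It also preserves $\mathfrak n$, because $\gamma^*u$ lies in $\mathfrak n$, which is closed under products and $p$-th roots. Hence $\CT\circ\,\tau_\gamma=\CT$.

\emph{Step 2: lifting.} Let $w$ be a coordinate and $\gamma\in\MM(R)$. We claim there is a unique $g=g(w,\gamma)\in\MM(\cO)$ with
\begin{equation}\label{lift}
(F-y(w))\,g=\gamma\,(F-y(\gamma^*w)).
\end{equation}
Since $\cO$ is perfect, we can divide on the left by a monic polynomial. So the right side is uniquely of the form $(F-y(w))g+c$, with $g$ a polynomial over $\cO$ and $c\in\cO$. Take adjoints and evaluate at $w$. By \eqref{kernel}, applied to both $w$ and $\gamma^*w$, we find $cw=0$. Thus $c=0$.

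Applying $\CT$ to the coefficients in \eqref{lift} gives
\begin{equation}\label{reduction}
\CT(g)^{(1)}=\gamma.
\end{equation}
In particular the constant coefficient of $g$ is a unit, which proves the claim. Uniqueness shows that
\begin{equation}\label{cocycle}
g(w,\gamma\gamma')=g(w,\gamma)\,g(\gamma^*w,\gamma').
\end{equation}

\emph{Step 3: evaluation.} The ideal $I=y(w)\cO$ does not depend on the coordinate $w$, and $\CT$ vanishes on it. Substituting $y(w)$ for $y$ defines an $\cO$-linear map
\[
\ev_w:\cS M\otimes\cO\to M\otimes\cK/I.
\]
Let $g=g(w,\gamma)$. Since $g$ is a polynomial, $g*y$ and the coefficients of $\kappa(g,y)$ are polynomials in $y$. Comparing \eqref{lift} with the remainder computation in Lemma \ref{division}, we see that their values at $y=y(\gamma^*w)$ are $y(w)$ and $\gamma$. By the definition of the action on $\cS M$, it follows that
\begin{equation}\label{equivariance}
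\ev_{\gamma^*w}(m\cdot g)=\ev_w(m)\cdot\gamma.
\end{equation}

\emph{Step 4: the retraction.} Given $\gamma_1,\dots,\gamma_s\in\MM(R)$, put
\[
u_0=u,\qquad u_i=\gamma_i^*u_{i-1},\qquad g_i=g(u_{i-1},\gamma_i).
\]
For $c\in\cC^s(\cS M)$, define
\[
(\varrho c)(\gamma_1,\dots,\gamma_s)=\CT\,\ev_{u_s}\,c(g_1,\dots,g_s)\in M\otimes R.
\]
This is natural in $R$, so it gives a map $\varrho:\cC^s(\cS M)\to\cC^s(M)$.

We check that $\varrho$ commutes with each term of \eqref{delta}. For the middle terms, this is \eqref{cocycle}. For the last term, it is \eqref{equivariance} together with the $R$-linearity of $\CT$. For the first term, note that $\tau_{\gamma_1}$ carries the coordinates and lifts attached to $(\gamma_2,\dots,\gamma_{s+1})$ to $u_1,\dots,u_{s+1}$ and $g_2,\dots,g_{s+1}$. Naturality of $c$ and Step 1 then give the required equality.

Finally, suppose $c\in\cC^s(M^{(1)})$. Naturality with respect to $\CT:\cO\to R$ and \eqref{reduction} show that $\varrho\iota c$ is $c$ precomposed with the inverse of $g\mapsto g^{(1)}$. So $\varrho\iota$ is an isomorphism.
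\end{proof}

\subsection{The Steinberg summand}\label{steinbergsec}

Fix $n\ge1$. Let $S=\FF_p[x_1,\dots,x_n]$, with each $x_i$ of degree one. Let $D$ be the Dickson algebra of $GL_n(\FF_p)$-invariants, with augmentation ideal $D^+$. Recall that $S$ is free over $D$, and that $D^+$ begins in degree $p^n-p^{n-1}$.

The Steinberg module of $GL_n(\FF_p)$ is simple and projective. Hence every module $Y$ has a natural direct summand $Y_{\mathrm{St}}$, its Steinberg isotypic part. We use the following results.

\begin{thm}[Mitchell--Priddy \cite{mp}, Mitchell \cite{mitchell}]\label{mitchell}\leavevmode
\begin{enumerate}
\item The summand $S_{\mathrm{St}}$ begins in degree $(p^n-1)/(p-1)-n$.
\item The summand $(S/D^+S)_{\mathrm{St}}$ is a free $\cP(n-2)$-module.
\end{enumerate}
\end{thm}

It follows that $S_{\mathrm{St}}$ is free over $\cP(n-2)$. To see this, filter $S$ by the powers of $D^+S$. The resulting quotients of $S_{\mathrm{St}}$ are the tensor products of the modules $(D^+)^j/(D^+)^{j+1}$ with the free module in (2), and so are free.

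\begin{prop}\label{factor}
The map $\iota_n:\omega^{p^nt}\to\cS^n\omega^t$ factors through a representation $W$ that is free over $\cP(n-2)$ and has all its weights at most $p^nt$.
\end{prop}
\begin{proof}
We first identify the dual of $\cS^n\omega^t$. Unwinding the definition, $\cS^n\omega^t$ is the quotient of $\FF_p[y_1^{\pm1},\dots,y_n^{\pm1}]$ by the span of the monomials having a positive exponent, and $\iota_n$ is the inclusion of the constants. For $g\in\GG(R)$, put
\[
\kappa_0=g,\qquad y_i'=\kappa_{i-1}*y_i,\qquad\kappa_i=\kappa(\kappa_{i-1},y_i).
\]
Then $g$ takes $m(y)$ to $m(y')\,a_0(\kappa_n)^t$. By construction,
\begin{equation}\label{tower}
(F-y_i')\cdots(F-y_1')\,g=\kappa_i\,(F-y_i)\cdots(F-y_1).
\end{equation}
Write $Q=y_1\cdots y_n$ and $Q'=y_1'\cdots y_n'$. The constant coefficients in \eqref{tower} give $a_0(\kappa_n)=a_0(g)\,Q'/Q$.

Let $\eta=d\log y_1\wedge\cdots\wedge d\log y_n$, and let $\Res$ denote the coefficient of $\eta$ in a form with poles along $Q=0$. The residue is invariant under substitutions that multiply each $y_i$ by a unit. (This is a universal identity, so it can be checked in characteristic zero. There the other monomial forms are exact, as is $d\log$ of a unit.) Hence the pairing $(m,\varphi)\mapsto\Res(mQ^t\varphi)$ identifies $\cS^n\omega^t$ with the graded dual of
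\[
Y_0=\omega^{-t}\otimes Q^{-t}\,\FF_p[y_1,\dots,y_n]\,\eta.
\]
Here and below, $\GG$ acts by substitution on the completion of a space of forms.

Next we embed $Y_0$ in a module with an action of $GL_n(\FF_p)$. Define elements of $S$ inductively by
\[
V_i=\big((F-y_{i-1})\cdots(F-y_1)\big)(x_i),\qquad y_i=V_i^{p-1}.
\]
The additive polynomial here is monic of degree $p^{i-1}$ and kills $x_1,\dots,x_{i-1}$. So $V_i$ is the product of the linear forms $x_i+v$, with $v$ in the span of $x_1,\dots,x_{i-1}$. By \eqref{tower} and induction, the substitution $x_j\mapsto g(x_j)$ takes $V_i$ to $\kappa_{i-1}(V_i)$, and hence takes $y_i$ to $y_i'$.

The product $L=V_1\cdots V_n$ has one linear factor from each line. It transforms under $GL_n(\FF_p)$ by the determinant, and $Q=L^{p-1}$. Put
\[
\theta=Q^{-t}L^{-1}\,dx_1\wedge\cdots\wedge dx_n,\qquad Y=\omega^{-t}\otimes S\theta.
\]
The actions of $\GG$ and $GL_n(\FF_p)$ commute, since $g$ is additive. The form $\eta$ remains nonzero in the variables $x_i$, because the Jacobian matrix of the $V_i$ is triangular with diagonal entries $\pm y_1\cdots y_{i-1}$. It is a linear combination of forms
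\[
[v_1,\dots,v_n]=d\log v_1\wedge\cdots\wedge d\log v_n
\]
with the $v_i$ linear. Therefore $Y_0\subset Y$, compatibly with $\GG$. We now make three observations.

\begin{enumerate}
\item \emph{The element $Q^{-t}\eta$ lies in $Y_{\mathrm{St}}$.} The form $[v_1,\dots,v_n]$ vanishes if the $v_i$ are dependent. Moreover,
\[
\sum_{i=0}^n(-1)^i[v_0,\dots,\widehat{v_i},\dots,v_n]=d\log(v_1/v_0)\wedge\cdots\wedge d\log(v_n/v_0)=0,
\]
as this is an $n$-form pulled back from $\mathbb P^{n-1}$. These relations present the Steinberg module \cite{ls}, so the forms span a copy of it.

\item \emph{The summand $Y_{\mathrm{St}}$ begins in weight $-p^nt$, which is the weight of $Q^{-t}\eta$ in $Y$.} The form $\theta$ is $GL_n(\FF_p)$-invariant, and its weight in $Y$ is $-p^nt-(p^n-1)/(p-1)+n$. Now apply Theorem \ref{mitchell}(1).

\item \emph{The summand $Y_{\mathrm{St}}$ is free over $\cP(n-2)$.} The quotient $P^i\theta/\theta$ is an invariant polynomial of degree $i(p-1)$, so it vanishes for $0<i<p^{n-1}$. By the Cartan formula, multiplication by $\theta$ is an isomorphism $S_{\mathrm{St}}\to Y_{\mathrm{St}}$ of $\cP(n-2)$-modules.
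\end{enumerate}

Let $W$ be the graded dual of $Y_{\mathrm{St}}$. It has the stated properties by (2) and (3). The dual of $Y_0\subset Y\to Y_{\mathrm{St}}$ is a map $W\to\cS^n\omega^t$. By (1), we can choose $w\in W$ of weight $p^nt$ whose value on $Q^{-t}\eta$ is $1$. It maps to the constant $1$. As its weight is maximal, it spans a subrepresentation $\omega^{p^nt}\subset W$.
\end{proof}

\subsection{Proof of Theorem A}

After replacing $x$ by $P^0x$ if necessary, we may assume $n\ge1$. Then $x$ lies in $H^s(\GG,\omega^{p^nt})$, where now $t=(p-1)N$. The hypothesis $s>pN$ says that $s(p^n-p^{n-1})>p^nt$. So Lemma \ref{line} shows that $H^s(\GG,W)=0$ for the representation $W$ of Proposition \ref{factor}. Hence $x$ maps to zero in $H^s(\GG,\cS^n\omega^t)$, and so also in $\cH^s(\cS^n\omega^t)$.

On the other hand, every map in \eqref{iterate} is injective on $\cH^s$, by Proposition \ref{retraction} and the natural isomorphism $\cH^*(M)\cong\cH^*(M^{(1)})$. Thus $x$ restricts to zero in $\cH^s(\omega^{p^nt})$, and Lemma \ref{detect} completes the proof. \qed

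\begin{proof}[Proof of the Corollary]
For (1), Theorem A gives $s\le2$. These lines are spanned by the $h_i$ and the $h_ih_j$, and $2^i+2^j$ is a power of $2$ only if $i=j$. For (2), the class $x^{p^e}$ has bidegree $(p^es,qp^{n+e}N)$, and $P^0$ is a ring map. For (3), take $e=1$. We have $(s,N)=(4,3)$ for $g_j$, and $(s,N)=(2,1)$ for $b_j$.
\end{proof}

\section{The cohomology of a unipotent Frobenius kernel}\label{paritysec}

In this section, $G$ is a connected reductive group over an algebraically closed field $\Bbbk$ of characteristic $p$, and modules are left modules. Fix a maximal torus, with character group $X$, roots $\Phi$ and Weyl group $\mathcal W$. Let $U$ be generated by the \emph{negative} root subgroups, so that the weights of $\Bbbk[U_1]$ are sums of positive roots. Fix $\rho\in X\otimes\mathbb Q$ with $\langle\rho,\alpha^\vee\rangle=1$ for all simple roots $\alpha$.

\subsection{An exact sequence in rank one}

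Let $C$ be an $SL_2$-module, with weight spaces $C_c$, raising operator $e$ and lowering operator $f$. Let $Z_c\subset C_c$ be the kernel of $f$, and let $K_c\subset C_c$ be the generalized kernel of $ef$. Thus $Z_c\subset K_c$. Since $C$ is locally finite, $K_c$ is a natural direct summand of $C_c$. In particular, it is an exact functor of $C$.

\begin{lem}\label{sl2}
Write $c-1=p(m-1)+r$ with $0\le r<p$.
\begin{enumerate}
\item If $C$ is finite dimensional, then $\dim K_c=\dim K_{c-2pm}$.
\item Suppose $C$ is free over $\Bbbk[f]/f^p$. If $r=0$, then $Z_c=K_c$. If $r>0$, there is an exact sequence
\[
0\to Z_c\to K_c\xrightarrow{f^r}Z_{c-2r}\to0.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume $C$ is simple. By Steinberg's tensor product theorem, $C=L(a)\otimes (C')^{(1)}$ with $0\le a<p$, and $e$ and $f$ act on the first factor. On $L(a)$, the operator $ef$ is diagonal, and its kernel is the lowest weight line. So $K_c$ vanishes unless $a=p-1-r$, in which case $K_c\cong C'_m$. The same description gives $K_{c-2pm}\cong C'_{-m}$, which has the same dimension.

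(2) For $i\in\ZZ$, put $\lambda_i=i(c-1-i)\in\FF_p$. Let $B_i\subset C_{c-2i}$ be the generalized $\lambda_i$-eigenspace of $ef$. The commutation relations show that the operator given by $ef-\lambda_i$ on $C_{c-2i}$ commutes with $e$ and $f$. Hence $\bigoplus B_i$ is stable under $e$ and $f$, and is a direct summand of $C$ over $\Bbbk[f]$. It is therefore free over $\Bbbk[f]/f^p$.

The only eigenvalue of $ef$ on $B_i$ is $\lambda_i$, and the same holds for $fe$ on $B_{i+1}$. So $f:B_i\to B_{i+1}$ is an isomorphism unless $\lambda_i=0$, that is, unless $i\equiv0$ or $i\equiv r$ modulo $p$.

We have $B_0=K_c$ and $Z_{c-2r}\subset B_r$. Freeness, followed by the isomorphisms for $r-p<i<0$, gives
\[
Z_{c-2r}=f^{p-1}B_{r-p+1}=f^rB_0.
\]
This settles the case $r=0$. If $r>0$, the isomorphisms for $0<i<r$ show that $f^r$ and $f$ have the same kernel on $B_0$.
\end{proof}

Now let $M$ be a finite dimensional $G$-module, and abbreviate $H^s_\mu=H^s(U_1,M)_\mu$. For a weight $\mu$ and a simple root $\alpha$, define integers $m$ and $r$ by
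\begin{equation}\label{mr}
\langle\mu,\alpha^\vee\rangle-1=p(m-1)+r,\qquad0\le r<p.
\end{equation}
Let $N\subset U$ be the unipotent radical of the minimal parabolic subgroup attached to $\alpha$. The group $SL_2$ attached to $\alpha$ normalizes $N$, so it acts on $\bigoplus_iH^s(N_1,M)_{\mu+i\alpha}$. Applying the functor $K_c$ with $c=\langle\mu,\alpha^\vee\rangle$ gives a subspace $K^s_\mu\subset H^s(N_1,M)_\mu$.

\begin{prop}\label{les}
We have $\dim K^s_\mu=\dim K^s_{\mu-pm\alpha}$. If $r=0$, restriction to $N_1$ is an isomorphism $H^s_\mu\to K^s_\mu$. If $r>0$, it fits into a long exact sequence
\[
\cdots\to H^{s-1}_{\mu-r\alpha}\to H^s_\mu\to K^s_\mu\to H^s_{\mu-r\alpha}\to H^{s+1}_\mu\to\cdots.
\]
\end{prop}
\begin{proof}
The first claim is Lemma \ref{sl2}(1). For the rest, let $I^\bullet$ be an injective resolution of $M$ over $G$. It remains injective over $U_1$ and $N_1$. So $C^\bullet=(I^\bullet)^{N_1}$ is a complex of $SL_2$-modules computing $H^*(N_1,M)$. Its terms are injective over $U_1/N_1$, which means that they are free over $\Bbbk[f]/f^p$. The kernel of $f$ on $C^\bullet$ is $(I^\bullet)^{U_1}$, which computes $H^*(U_1,M)$. Apply Lemma \ref{sl2}(2) to $\bigoplus_iC^\bullet_{\mu+i\alpha}$ and take cohomology, using that $K_c$ is exact.
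\end{proof}

\subsection{Parity}

\begin{defn}
A \emph{sign function} is a map $\pi:X/p\ZZ\Phi\to\{0,1,-1\}$ such that $\pi(\mu-r\alpha)=-\pi(\mu)$ whenever $\alpha$ is simple and the integer $r$ of \eqref{mr} is nonzero. We say $M$ is \emph{$\pi$-pure in weight $\mu$} if $H^s_\mu=0$ whenever $\pi(\mu)\ne(-1)^s$.
\end{defn}

Let $\lambda\in\rho+X$ be regular and dominant. Let $\Phi_\lambda^+$ be the set of positive roots $\beta$ with $\langle\lambda,\beta^\vee\rangle\in p\ZZ$, and let $\mathcal W^\lambda$ be the set of $w\in\mathcal W$ that take $\Phi_\lambda^+$ to positive roots. Put
\[
\pi_\lambda(\mu)=\begin{cases}\sgn(w)&\text{if }\mu\equiv\rho-w\lambda\pmod{p\ZZ\Phi}\text{ for some }w\in\mathcal W^\lambda,\\0&\text{otherwise.}\end{cases}
\]
By Lemma \ref{signs}, this is a well-defined sign function.

\begin{prop}\label{reduce}
Let $\pi$ be a sign function. If $M$ is $\pi$-pure in every antidominant weight, then it is $\pi$-pure in every weight.
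\end{prop}
\begin{proof}
Suppose not. Every weight of $H^*(U_1,M)$ is a weight of $M$ plus a sum of positive roots. So we can choose a weight $\mu$, minimal in the root order, for which there is a nonzero class $\zeta\in H^s_\mu$ with $\pi(\mu)\ne(-1)^s$. By hypothesis, $\langle\mu,\alpha^\vee\rangle>0$ for some simple root $\alpha$.

The divided powers $f^{(i)}$ attached to $\alpha$ act on $H^s(U_1,M)$, compatibly with restriction to $N_1$. We claim that $f^{(i)}\zeta=0$ for all $i>0$. If $p\nmid i$, this holds because $f^{(i)}$ is a multiple of $f$. If $p\mid i$, then $\pi(\mu-i\alpha)=\pi(\mu)$, so $H^s_{\mu-i\alpha}=0$ by minimality.

The restriction of $\zeta$ to $N_1$ therefore generates an $SL_2$-module all of whose weights are positive. Such a module is zero. By Proposition \ref{les}, we must have $r>0$ and $H^{s-1}_{\mu-r\alpha}\ne0$. But $\pi(\mu-r\alpha)=-\pi(\mu)\ne(-1)^{s-1}$, which contradicts minimality.
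\end{proof}

Purity reduces the computation to the antidominant weights. Put $P_\mu(z)=\sum_s\dim H^s_\mu\,z^s$.

\begin{prop}\label{recursion}
Suppose $M$ is $\pi$-pure in every weight. Then
\begin{equation}\label{euler}
\sum_\mu\pi(\mu)P_\mu(1)\,e^\mu=\ch M\cdot\prod_{\beta>0}\frac{1-e^\beta}{1-e^{p\beta}}.
\end{equation}
Moreover, for each simple root $\alpha$, with $m$ and $r$ as in \eqref{mr},
\begin{equation}\label{rec}
P_\mu=\begin{cases}P_{\mu-pm\alpha}&\text{if }r=0,\\ P_{\mu-pm\alpha}+z\,\big(P_{\mu-r\alpha}-P_{\mu-(pm+r)\alpha}\big)&\text{if }r>0.\end{cases}
\end{equation}
If $\langle\mu,\alpha^\vee\rangle>0$, then all the weights on the right are smaller than $\mu$.
\end{prop}
\begin{proof}
Each weight space of the normalized cochain complex is finite dimensional. Its Euler characteristic is $\ch M/\ch\Bbbk[U_1]$, which is the right side of \eqref{euler}. By purity, it is also the left side.

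The case $r=0$ of \eqref{rec} is immediate from Proposition \ref{les}, so suppose $r>0$. If $\pi(\mu)=(-1)^s$, purity cuts the long exact sequence down to
\[
0\to K^{s-1}_\mu\to H^{s-1}_{\mu-r\alpha}\to H^s_\mu\to K^s_\mu\to0.
\]
So the coefficient of $z^s$ in $P_\mu-zP_{\mu-r\alpha}$ is $\dim K^s_\mu-\dim K^{s-1}_\mu$. If $\pi(\mu)\ne(-1)^s$, this coefficient is zero. In both cases, it does not change when $\mu$ is replaced by $\mu-pm\alpha$. Finally, $\langle\mu,\alpha^\vee\rangle>0$ means that $m\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $M=\Bbbk$ and $\pi=\pi_\rho$. An antidominant sum of positive roots has nonpositive inner product with itself, so it is zero. The weight zero part of $H^*(U_1,\Bbbk)$ is $\Bbbk$ in degree zero, and $\pi_\rho(0)=1$. By Proposition \ref{reduce}, the module $\Bbbk$ is $\pi_\rho$-pure in every weight, so Proposition \ref{recursion} applies. The recursion determines every $P_\mu$, since $P_0=1$ and $P_\mu=0$ unless $\mu$ is a sum of positive roots.
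\end{proof}

\section{The $E_2$ page of the May spectral sequence}\label{maysec}

\subsection{Review of the associated graded Steenrod algebra}

\begin{warn}
We use May's original filtration of $\cA$, by powers of the augmentation ideal. Other filtrations are in use at odd primes, and they give different $E_2$ pages.
\end{warn}

May \cite{maythesis,may66} shows that $E^0\cA$ is the restricted enveloping algebra of a Lie superalgebra. It has a basis of even elements $P_i^j$ dual to the $\xi_i^{p^j}$ and, for odd $p$, odd elements $Q_i$ dual to the $\tau_i$. The restriction vanishes on the $P_i^j$, and up to antisymmetry the nonzero brackets are
\[
[P_i^{j+l},P_l^j]=P_{i+l}^j,\qquad[P_i^j,Q_j]=Q_{i+j}.
\]

A cochain of weight $(\mu_0,\dots,\mu_n)$ can only involve the $\xi_i^{p^j}$ with $i+j\le n$ and the $\tau_i$ with $i\le n$. So we fix $n$ and discard the other generators. We also extend scalars to $\Bbbk$.

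Let $G=GL(V)$, where $V$ has basis $a_0,\dots,a_n$ dual to the $Q_i$, with weights $e_0,\dots,e_n$. Take the positive roots to be the $e_j-e_i$ with $i<j$, and take $\rho=(0,1,\dots,n)$. The brackets above identify the span of the $P_i^j$ with the restricted Lie algebra of $U$. For odd $p$, the $Q_i$ generate a normal exterior subalgebra, whose cohomology is the symmetric algebra $S^*V$. The Cartan--Eilenberg spectral sequence collapses, because the weight determines the symmetric degree $k=\sum\mu_i$. Thus
\begin{equation}\label{identify}
E^s_\mu\otimes\Bbbk\cong H^{s-k}(U_1,S^kV)_\mu.
\end{equation}
For $p=2$, only $k=0$ occurs, and \eqref{identify} holds for that value.

\subsection{The antidominant weights}

Let $U'\subset U$ be the corresponding group for the basis $a_1,\dots,a_n$.

\begin{lem}\label{localize}
If $\mu_0\ge0$, then
\[
H^s(U_1,S^*V)_\mu\cong\big(\Bbbk[a_0^{\pm1},a_1^p,\dots,a_n^p]\otimes H^s(U_1',\Bbbk)\big)_\mu.
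\]
\end{lem}
\begin{proof}
The vector $a_0$ is fixed by $U$, so we may form $M=S^*V[a_0^{-1}]$. The weights of $M/S^*V$ have negative zeroth coordinate, and those of $\Bbbk[U_1]$ have nonpositive zeroth coordinate. Hence $S^*V$ and $M$ have the same cochains in weight $\mu$.

We have $U=R\rtimes U'$, where $R$ is the group of maps $a_i\mapsto a_i+t_ia_0$ for $1\le i\le n$. It acts on the variables $a_i/a_0$ by translation. So $M$ is injective over $R_1$, with invariants $\Bbbk[a_0^{\pm1},a_1^p,\dots,a_n^p]$. The group $U_1'$ acts trivially on these invariants, and the claim follows from the Lyndon--Hochschild--Serre spectral sequence.
\end{proof}

\subsection{Proof of Theorem B}

Fix $k\ge0$, and put $\lambda=(-k,1,\dots,n)$. The map $w\mapsto w\lambda$ identifies $\mathcal W^\lambda$ with $\Sigma_k$. By \eqref{identify}, the first claim of the theorem says that $S^kV$ is $\pi_\lambda$-pure in every weight. By Proposition \ref{reduce}, we may assume $\mu_0\ge\cdots\ge\mu_n$. Since $\sum\mu_i=k$, we then have $\mu_0\ge0$.

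Suppose $H^s(U_1,S^kV)_\mu\ne0$. By Lemma \ref{localize}, we have $\mu_0\equiv k$ modulo $p$, and $(\mu_1,\dots,\mu_n)$ is congruent to a weight of $H^s(U_1',\Bbbk)$. Now apply the purity statement in the proof of Theorem C to $GL_n$. It gives a rearrangement $\sigma'$ of $(1,\dots,n)$, with congruent entries increasing, such that $\mu_i\equiv i-\sigma_i'$ for $i\ge1$ and $\sgn(\sigma')=(-1)^s$. Then $\sigma=(-k,\sigma')$ lies in $\Sigma_k$ and shows that $\pi_\lambda(\mu)=(-1)^s$. This proves purity.

It remains to evaluate \eqref{euler}. The character of $S^kV$ is the complete symmetric polynomial $\mathsf h_k$, and the Weyl character formula reads
\begin{equation}\label{weyl}
\mathsf h_k(x)\prod_{i<j}(1-x_j/x_i)=\sum_{w\in\mathcal W}\sgn(w)\,x^{\rho-w\lambda}.
\end{equation}
Each $w\lambda$ is obtained from a unique $\sigma\in\Sigma_k$ by permuting congruent entries. Write $k=k_0+pl$ with $0\le k_0<p$, and let $\bar\sigma\in\Sigma_{k_0}$ be $\sigma$ with $-k$ replaced by $-k_0$. The entries of $\bar\sigma$ in any one residue class form an arithmetic progression of difference $p$. So we can apply \eqref{weyl} to each residue class, in the variables $x_i^p$. The terms belonging to $\sigma$ then add up to
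\[
\sgn(\sigma)\,x^{\rho-\bar\sigma}\;\mathsf h_l\big(x_i^p:\sigma_i\equiv-k\big)\prod_{\substack{i<j\\ \sigma_i\equiv\sigma_j}}(1-x_j^p/x_i^p).
\]
Divide by $\prod_{i<j}(1-x_j^p/x_i^p)$. Every weight $\mu$ in the result has $\pi_\lambda(\mu)=\sgn(\sigma)$, so the signs in \eqref{euler} cancel. Summing over $\sigma$, $l$ and $k_0$ gives the formula for odd $p$. For $p=2$, we take only $k=0$. \qed

\medskip
The same argument separates the cohomological degrees. Put $E_\mu(z)=\sum_s\dim E^s_\mu\,z^s$.

\begin{thm}\label{mayrec}
The polynomials $E_\mu$ are determined by the following rules, in which $k=\sum\mu_i$.
\begin{enumerate}
\item We have $E_0=1$. We have $E_\mu=0$ if some sum $\mu_i+\cdots+\mu_n$ is negative, or if $p=2$ and $k\ne0$.
\item If $\mu_{i+1}>\mu_i$, put $\alpha=e_{i+1}-e_i$ and write $\mu_{i+1}-\mu_i-1=p(m-1)+r$ with $0\le r<p$. Then \eqref{rec} holds with $E$ in place of $P$.
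\item If $p$ is odd, $k>0$ and $\mu_0\ge0$, then
\[
E_\mu=z^k\sum_\nu E_{(0,\,\mu_1-p\nu_1,\,\dots,\,\mu_n-p\nu_n)},
\]
where $\nu$ runs over the tuples of nonnegative integers with $p\sum\nu_i=k-\mu_0$.
\end{enumerate}
\end{thm}
\begin{proof}
Rule (1) holds already on cochains. Rule (2) is Proposition \ref{recursion}, and rule (3) is Lemma \ref{localize}.

Rule (2) lowers one of the sums in (1) and fixes the others. So after finitely many steps we are left with weakly decreasing weights. If $k=0$, rule (1) evaluates these. If $k>0$, rule (3) reduces them to the case $k=0$.
\end{proof}

\begin{ex}
For $p=2$, rule (2) gives
\[
E_{(-1,-1,1,1)}=E_{(-1,1,-1,1)}+zE_{(-1,0,0,1)}=z^2+0.
\]
This is May's class $h_0(1)$. For $p=3$, it gives
\[
E_{(-3,0,0,3)}=E_{(0,-3,0,3)}+zE_{(-1,-2,0,3)}=(z^2+z^4)+z\cdot z^3.
\]
There is no term in degree six, so $b_{1,0}b_{1,1}b_{1,2}=0$ on the $E_2$ page at the prime $3$.
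\end{ex}

\section{Additional lemmas}\label{lemmasec}

\begin{lem}\label{priddy}
In the notation of Lemma \ref{detect}, the map $H^s(\FF_p[\Gamma^\bullet])\to H^s(\FF_p[X_\bullet])$ is injective.
\end{lem}
\begin{proof}
Let $\cP_{\le m}\subset\cP$ be the annihilator of the ideal $(\xi_{m+1},\xi_{m+2},\dots)$. This filtration is multiplicative, because degrees of polynomials in $F$ add. Each $P^i$ lies in $\cP_{\le1}$, so $\cP_{\le m}$ contains the admissible monomials of length at most $m$. By counting dimensions, they form a basis of it. Thus the associated graded algebra is defined by the quadratic parts of the Adem relations, and the admissible monomials are a Poincar\'e--Birkhoff--Witt basis for it. Priddy \cite{priddy} shows that such an algebra is Koszul: the part of its bar complex of total length $m$ has homology only in degree $m$.

Filter the bar complex $\mathcal B$ of $\cP$ by total length. It follows that $H_s(\mathcal B/\mathcal B_{\le s})=0$, so $H_s(\mathcal B_{\le s})\to H_s(\mathcal B)$ is surjective. This map is the graded dual of the one in the statement.
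\end{proof}

\begin{lem}\label{line}
Let $W$ be a representation of $\GG$ that is free over $\cP(n-2)$ and has all its weights at most $m$. Then $H^s(\GG,W)=0$ whenever $s(p^n-p^{n-1})>m$.
\end{lem}
\begin{proof}
Let $\mathbb H\subset\GG$ be the subgroup scheme defined by $a_i^{p^{n-i}}=0$ for $1\le i\le n$ and $a_i=0$ for $i>n$. Its intersection with $\Gamma$ is dual to $\cP(n-2)$, so $W$ is injective over $\mathbb H$. Let $J$ be the quotient of $\operatorname{ind}_{\mathbb H}^{\GG}\FF_p$ by the constants. The defining equations of $\mathbb H$ have degree at least $d=p^n-p^{n-1}$, so the weights of $J$ are at most $-d$.

The middle term of the exact sequence
\[
0\to W\to\operatorname{ind}_{\mathbb H}^{\GG}W\to W\otimes J\to0
\]
is injective, and $W\otimes J$ is again injective over $\mathbb H$. By induction, $H^s(\GG,W)$ is a quotient of $H^0(\GG,W\otimes J^{\otimes s})$. This group vanishes when $m-sd<0$, since all the weights are then negative.
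\end{proof}

\begin{lem}\label{signs}
The function $\pi_\lambda$ is a well-defined sign function.
\end{lem}
\begin{proof}
Suppose $w,w'\in\mathcal W^\lambda$ and $w\lambda\equiv w'\lambda$ modulo $p\ZZ\Phi$. The stabilizer of $\lambda$ in the affine Weyl group $\mathcal W\ltimes p\ZZ\Phi$ is generated by reflections. So $w^{-1}w'$ lies in the Weyl group of the root system $\Phi_\lambda=\pm\Phi_\lambda^+$. Both $w\Phi_\lambda^+$ and $w'\Phi_\lambda^+$ are the set of positive roots in $w\Phi_\lambda$. Hence $w^{-1}w'$ preserves $\Phi_\lambda^+$, and $w=w'$.

Now suppose $\mu\equiv\rho-w\lambda$ with $w\in\mathcal W^\lambda$, and let $\alpha$ be simple. Then $r\equiv-\langle w\lambda,\alpha^\vee\rangle$ modulo $p$, so $\mu-r\alpha\equiv\rho-s_\alpha w\lambda$. If $r\ne0$, then $\alpha\notin w\Phi_\lambda^+$, and therefore $s_\alpha w\in\mathcal W^\lambda$. Thus $\pi_\lambda(\mu-r\alpha)=-\pi_\lambda(\mu)$ whenever $\pi_\lambda(\mu)\ne0$. The remaining case follows, because $\mu\mapsto\mu-r\alpha$ is an involution of $X/p\ZZ\Phi$.
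\end{proof}

\end{document}
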